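\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{sublemma}{}[theorem]
\newcommand{\bd}{\partial}

\begin{document}

\title{A Splitter Theorem for Large $5$-connected Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A splitter theorem says that a highly connected graph or matroid can be made slightly smaller while keeping both its connectivity and a specified minor. Such theorems are known for $3$-connected matroids and for internally $4$-connected graphs and binary matroids. We prove one for $5$-connected graphs. There is an absolute constant $h$ such that, if $G$ is a $5$-connected graph with an $N$-minor and $G$ has more than $(|V(N)|+1)^h$ vertices, then $G$ has a $5$-connected proper minor with an $N$-minor and with at most $h$ fewer edges than $G$. The size of the step does not depend on $N$. For every $k\ge 6$, the corresponding statement for $k$-connected graphs is false.
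\end{abstract}

\maketitle

\section{Introduction}

Tutte's Wheel Theorem~\cite{tutte} shows that a $3$-connected graph other than a wheel stays $3$-connected when a suitable edge is deleted or contracted. The Splitter Theorem of Seymour~\cite{seymour}, found for graphs also by Negami~\cite{negami}, shows that a prescribed $3$-connected minor can be kept as well. These two kinds of result, chain theorems and splitter theorems, are the usual basis for inductive arguments about highly connected graphs and matroids. In this paper, we prove a splitter theorem for $5$-connected graphs or, equivalently, for simple vertically $5$-connected graphic matroids.

We first recall what is known at lower connectivity. Johnson and Thomas~\cite{jt} proved a splitter theorem for internally $4$-connected graphs, and Geelen and Zhou~\cite{gz} proved one for internally $4$-connected binary matroids. Both allow the intermediate minors to be less highly connected. Chun, Mayhew, and Oxley proved a chain theorem for internally $4$-connected binary matroids~\cite{cmochain}. A series of nine papers, which includes that of Chun and Oxley~\cite{co7} and ends with~\cite{cmo9}, then turned it into a splitter theorem with no loss of connectivity. Each step there removes at most three elements, or is one of several special moves, most of which have unbounded size.

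Martinov's work~\cite{martinov} implies that, in a large $4$-connected graph, one or two edges can be contracted keeping $4$-connectivity. Kriesell~\cite{kr02,kr07} conjectured that every large $5$-connected graph can similarly be contracted to a $5$-connected graph with a bounded, positive number of vertices fewer. He noted that toroidal triangulations of large face-width lead to counterexamples for every connectivity above five. He also proved the following~\cite{kr07}; for other partial results, see~\cite{kr11,qgy}. A $5$-connected graph is \emph{essentially $6$-connected} if each $5$-vertex cut leaves exactly two components, one of which is a single vertex.

\begin{theorem}
Every essentially $6$-connected graph with at least $13$ vertices can be contracted to a $5$-connected graph that has between one and four fewer vertices.
\end{theorem}

None of these results on $5$-connected graphs keeps a specified minor. The next theorem is our main result. It assumes nothing about the connectivity of $N$.

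\begin{theorem}\label{main}
There is an integer $h$ with the following property. Let $N$ be a non-empty graph and let $G$ be a $5$-connected graph with an $N$-minor. If $|V(G)|>(|V(N)|+1)^h$, then $G$ has a $5$-connected proper minor $G'$ with an $N$-minor such that $|E(G)|-|E(G')|\le h$.
\end{theorem}

Thus no unbounded moves are needed until $G$ is within a fixed polynomial of the size of $N$. The theorem says nothing about smaller $G$, and the proof gives no explicit value for $h$.

\begin{corollary}
Every $5$-connected graph with an $N$-minor can be reduced to a graph with at most $(|V(N)|+1)^h$ vertices by steps that each remove at most $h$ edges and keep both $5$-connectivity and an $N$-minor. In particular, the minor-minimal $5$-connected graphs with an $N$-minor have size polynomial in the size of $N$.
\end{corollary}

The case $N=K_1$ gives the statement that Kriesell conjectured. Apply the theorem to a minimally $5$-connected spanning subgraph of $G$. The resulting minor has between $1$ and $h$ fewer vertices, and enlarging its branch sets to cover $V(G)$ only adds edges. By the same argument, Kriesell's examples show that Theorem~\ref{main} fails for every connectivity above five.

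The difficulty in keeping $N$ is that the paths of a model of $N$ may cover $G$. They then restrict which edges can be contracted, and local changes may join up their ends wrongly. We show that, in most places, it is enough to keep a directed flow, with no regard to how its ends are paired. We then find a contraction that keeps the flow by creating one vertex of degree four and moving it until it disappears.

Moving a single defect is modelled on the treatment of $4$-element fans in~\cite{co7}. Section~\ref{proof} uses three further ideas from elsewhere: replacing a subgraph with small boundary by a smaller equivalent one~\cite{meta}, passing to an unbreakable set~\cite{chitnis,kt}, and repeating a permutation of paths until it cancels, which is related to the treatment of twists in~\cite{kntw}.

Section~\ref{prelim} states a local version of the theorem, and Sections~\ref{tight} and~\ref{block} develop the tools for it. Section~\ref{outline} outlines the argument and identifies three configurations, which are treated in Sections~\ref{AC} and~\ref{B}. Section~\ref{soundsec} proves the local version, and Section~\ref{proof} deduces Theorem~\ref{main}.

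\section{Preliminaries}\label{prelim}

Graphs are simple, and parallel edges created by contraction are discarded. For a set $X$ of vertices, $\bd X$ is the set of \emph{neighbours} of $X$, that is, the vertices outside $X$ with a neighbour in $X$. We write $d(X)=|\bd X|$. The function $d$ is submodular. The \emph{link} of a vertex $v$ is the subgraph induced by $\bd v$.

A \emph{host} consists of a possibly infinite graph $G$, a partition of $V(G)$ into sets $H$ and $Z$, and a set $R$ of arcs, subject to the conditions below. A \emph{piece} is a non-empty finite subset of $H$.
\begin{itemize}
\item[(H1)] Every vertex of $H$ has finite degree.
\item[(H2)] For each $j$, the pieces with at most $j$ neighbours have bounded size.
\item[(H3)] Each arc is an ordered pair of adjacent vertices of $H$. At each vertex, the in-degree and out-degree are equal and are at most one.
\end{itemize}
A \emph{flow} of the host is a set of arcs that satisfies (H3) and differs from $R$ in finitely many arcs. Directed cycles, even of length two, are allowed, and can be deleted from a flow.

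Let $F$ be a finite set of edges. Its \emph{blobs} are the vertex sets of the components of $(V(G),F)$. Suppose no blob contains two vertices of $Z$, and put a vertex of $G/F$ in $Z$ when its blob meets $Z$. Then (H1) and (H2) are inherited. We call $G/F$ a \emph{reduction} of $G$ if it has a set of arcs that satisfies (H3) and differs from $R$ in finitely many arcs. In that case, $G/F$ is a host. The reduction is \emph{proper} if $F\ne\emptyset$. A reduction of a reduction is a reduction.

A piece is \emph{bad} if it has at most four neighbours, and \emph{tight} if it has exactly five. A host is \emph{sound} if it has no bad piece. The local version of the main theorem is the following.

\begin{theorem}\label{local}
Every sound host in which $H$ is non-empty has a proper sound reduction.
\end{theorem}

A vertex of $H$ is \emph{free} if some flow avoids it, and is \emph{bound} otherwise. For $v\in H$, an edge $vt$ is \emph{safe at $v$} if $v$ is free or if $vt$ is an arc of some flow, in either direction. In that case, $G/vt$ is a reduction. Reversing $R$ changes none of these notions.

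A vertex $y$ of degree four is the \emph{flaw} of a host if $\{y\}$ is the only bad piece. A host with a flaw is \emph{stuck} if it has no sound reduction. An edge at the flaw is called \emph{safe} if it is safe at the flaw. We write $D$ for the set of vertices of $H$ of degree five in the host being discussed.

The neighbours of a tight piece $A$ are its \emph{terminals}. A terminal is \emph{pendant} if it has only one neighbour in $A$. A \emph{blocker} of an edge is a tight piece that has both ends of the edge as terminals. The one-vertex blockers are the common neighbours of the ends that lie in $D$.

Until the end of Section~\ref{tight}, $G$ is a host that is sound or has a flaw $y$. Conditions on $y$ are void when $G$ is sound.

\begin{lemma}\label{basic}
\begin{itemize}
\item[(i)] If two tight pieces meet and do not both contain $y$, then their union is tight.
\item[(ii)] Let $A$ be a tight piece with $y\notin A$ and $|A|\ge2$. If a pendant terminal $s$ has $x$ as its neighbour in $A$, then $\bd(A-x)=(\bd A-s)\cup x$.
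\item[(iii)] Let $vt$ be an edge with $v\in H$, where $v=y$ if $G$ has a flaw. The bad pieces of $G/vt$ are the blockers of $vt$, and each has four neighbours there.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from submodularity. In (ii), $A-x$ has at least five neighbours, all in the given set. For (iii), a piece containing the new vertex has as many neighbours as the corresponding piece of $G$, which is not $\{y\}$. Any other piece loses a neighbour exactly when it is adjacent to both $v$ and $t$.
\end{proof}

Given a tight piece $A$ and a flow, call an arc \emph{inner} if both its ends are in $A\cup\bd A$. Apart from cycles, the inner arcs form disjoint paths from a set $S^-$ of terminals to a disjoint set $S^+$ of terminals. Thus $|S^-|=|S^+|\le 2$. We get another flow by replacing the inner arcs with any disjoint paths from $S^-$ to $S^+$ whose interiors lie in $A$. A terminal is \emph{occupied} if it meets two arcs that are not inner.

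\begin{lemma}\label{route}
Let $A$ be a tight piece containing no bad piece. Let $S^-$ and $S^+$ be disjoint sets of terminals of equal size.
\begin{itemize}
\item[(i)] If $|A|\ge 2$, there are $|S^-|$ disjoint paths from $S^-$ to $S^+$ whose interiors are non-empty and lie in $A$. Hence, if some flow leaves a pendant terminal $v\in H$ unoccupied, then the edge from $v$ to $A$ is safe at $v$.
\item[(ii)] If $|A|=1$, there are $|S^-|$ disjoint paths from $S^-$ to $S^+$ with interiors in $A$, provided that $|S^-|\le1$ or some edge joins $S^-$ to $S^+$.
\end{itemize}
\end{lemma}

\begin{proof}
Every component of $G[A]$ is adjacent to all five terminals. This gives (ii), and gives the paths in (i) when $|S^-|\le 1$. Suppose $|S^-|=2$ and the paths in (i) do not exist. Delete the fifth terminal and the edges between terminals from $G[A\cup\bd A]$. By Menger's Theorem, one vertex $x$ meets all remaining paths from $S^-$ to $S^+$, and $x\in A$. Each component of $G[A-x]$ then has at most four neighbours; a contradiction. Finally, the rerouted flow in (i) either avoids $v$ or uses its edge to $A$.
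\end{proof}

\begin{lemma}\label{bound}
Let $v$ be bound, with $t_1\to v\to t_2$ in some flow. Then $t_1$ and $t_2$ are distinct and non-adjacent. Suppose $Y$ is a tight piece containing no bad piece, $v\in\bd Y$, and $t_1,t_2\in Y\cup\bd Y$. Then $Y$ is a single vertex $s$, where $\bd s=\{v,t_1,t_2,s^-,s^+\}$ and the flow contains $s^-\to s\to s^+$. Moreover, no edge joins $\{t_1,s^-\}$ to $\{t_2,s^+\}$.
\end{lemma}

\begin{proof}
The first assertion is clear. Both arcs at $v$ are inner, so $v\notin S^-\cup S^+$. As no flow avoids $v$, Lemma~\ref{route} implies that $|Y|=1$, that $|S^-|=2$, and that no edge joins $S^-$ to $S^+$. Neither $t_i$ is $s$, since $t_1$ and $t_2$ are non-adjacent. Hence $t_1\in S^-$ and $t_2\in S^+$, and the second path passes through $s$.
\end{proof}

\section{Some results for tight pieces}\label{tight}

By (H2), every tight piece lies in a maximal one. Let $X$ be a maximal tight piece and put $S=\bd X$. We call a neighbour \emph{inner} if it is in $X\cup S$, and \emph{outer} otherwise.

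\begin{lemma}\label{outer}
A piece $Y$ that avoids $X$ and contains $j\ge1$ terminals has at least $j+1$ outer neighbours. A tight piece that meets $X$ and avoids $y$ is contained in $X$.
\end{lemma}

\begin{proof}
By maximality, $d(X\cup Y)\ge6$, and exactly $5-j$ neighbours of $X\cup Y$ are in $S$. The second assertion follows from Lemma~\ref{basic}(i).
\end{proof}

\begin{lemma}\label{test}
Suppose $y\in X\cup S$. Form $G'$ by contracting edges of $G[X\cup S]$ without identifying two terminals. Regard $S$ as a subset of $V(G')$, and let $B$ be the set of other vertices that arise from $X$. Call neighbours in $B\cup S$ inner. Suppose $B$ contains no bad piece.
\begin{itemize}
\item[(i)] If every terminal has at least three inner neighbours, then $G'$ has no bad piece.
\item[(ii)] Suppose $|B|\ge2$, or $|B|=1$ and $G'[S]$ has a component with at least four vertices. Then $B$ is a maximal tight piece, and every bad piece is a single terminal with at most two inner neighbours.
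\item[(iii)] $G'$ is a reduction if $|B|\ge2$. It is also a reduction if $|B|=1$ and, for some flow, $|S^-|\le1$ or an edge of $G'$ joins $S^-$ to $S^+$. In both cases, only inner arcs need be changed.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose $B\ne\emptyset$. Then $\bd B=S$. For each finite $Y\subseteq H-X$, the set $B\cup Y$ has the same neighbours in $G'$ as $X\cup Y$ has in $G$. Thus $B$ is a maximal tight piece, and (iii) follows from Lemma~\ref{route}.

Let $Y$ be a bad piece of $G'$. It avoids $B$, since otherwise
\[d(Y)\ge d(Y\cup B)+d(Y\cap B)-d(B)\ge5.\]
It meets $S$, since otherwise it is a bad piece of $G$ other than $\{y\}$. Say it contains $j$ terminals. By Lemma~\ref{outer}, it has at most $3-j$ inner neighbours. Hence each of its terminals has at most two inner neighbours, and (i) holds.

In (ii), $Y$ has a neighbour in $B$, so $j\le2$. Suppose $j=2$. Then $Y$ has just one inner neighbour $x$, and $x\in B$. If $|B|\ge2$, then $B-x$ is bad. If $|B|=1$, then we contradict the hypothesis on $G'[S]$. Thus $j=1$. If $Y-S$ is non-empty, it has at least five neighbours, none of them in $B$. At least four of these are neighbours of $Y$, which also has a neighbour in $B$; a contradiction.
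\end{proof}

Now let $A$ be a tight piece contained in $X$. There are five disjoint paths from $\bd A$ to $S$ in $G[(X-A)\cup S]$. Otherwise, by Menger's Theorem, some bad piece contains $A$. Extend these paths to a partition of $(X-A)\cup S$ into five connected sets, the \emph{strands}. For $s\in\bd A$, let $P_s$ be the strand containing $s$, and let $\bar s$ be its vertex in $S$. To \emph{shrink} $A$ is to contract each strand $P_s$ to $\bar s$. Call $s$ \emph{thin} if it is pendant and $P_s$ is adjacent to exactly one other strand.

\begin{lemma}\label{strand}
\begin{itemize}
\item[(i)] If $s\ne y$ and $P_s$ is adjacent to no other strand, then either $P_s=\{s\}$, or $s$ has at least four neighbours in $A$.
\item[(ii)] Suppose $P_s$ and $P_t$ are adjacent to no third strand, and $s$ and $t$ together have at most two neighbours in $A$. Then $(P_s\cup P_t)\cap X\subseteq\{y\}$.
\item[(iii)] Suppose $|A|\ge2$, and $y$ is a terminal of $A$ that is adjacent to another terminal. Then shrinking $A$ gives a reduction in which $A$ is a maximal tight piece. Every bad piece of it is $\{\bar s\}$ for some thin $s$, where $\bar s$ has two inner and two outer neighbours.
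\end{itemize}
\end{lemma}

\begin{proof}
In (i), $P_s-\{s,\bar s\}$ has at most two neighbours, so it is empty. If $s\ne\bar s$, then $s$ has degree at least five and has only one neighbour outside $A$. In (ii), the given set has at most four neighbours.

For (iii), apply Lemma~\ref{test}. A bad terminal $\bar s$ has at most two inner neighbours. If $P_s$ were adjacent to no other strand, then, by (i), $\bar s$ would have the degree that $s$ has in $G$, which is at least five. Hence $s$ is thin. Lemma~\ref{outer} gives the two outer neighbours.
\end{proof}

\begin{lemma}\label{term}
Suppose $G$ is stuck, $y\in S$, and $y$ has exactly two inner neighbours, $w\in X$ and $m\in S$.
\begin{itemize}
\item[(i)] If $m$ has at least three inner neighbours, then some flow leaves $y$ unoccupied.
\item[(ii)] Suppose some flow leaves $y$ unoccupied. Then $yw$ is safe if $|X|\ge2$. It is also safe if each vertex of $S-\{y,m\}$ is adjacent either to $m$ or to both other vertices of $S-\{y,m\}$.
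\end{itemize}
\end{lemma}

\begin{proof}
Suppose (i) fails. Then $y$ is bound, and a flow contains $o_1\to y\to o_2$, where $o_1$ and $o_2$ are the outer neighbours of $y$. As $G$ is stuck, each edge $yo_i$ has a blocker $Y_i$. By Lemma~\ref{outer}, $Y_i$ avoids $X$. By Lemma~\ref{bound}, it avoids $o_{3-i}$. Hence $m\in Y_i$. Thus $Y_1\cup Y_2$ is tight, and Lemma~\ref{bound} shows that it is $\{m\}$. As $m$ has three inner neighbours and is adjacent to $o_1$ and $o_2$, the piece $\{y,m\}$ has only two outer neighbours. This contradicts Lemma~\ref{outer}.

For (ii), by Lemma~\ref{route}(i), we may assume that $X=\{w\}$. We may also assume that the flow uses $y$ but not $yw$ and, by symmetry, that $m\to y$. If $w$ is unused, replace this arc by $m\to w\to y$. Now suppose $u\to w\to v$. If $v=m$, replace $w\to m\to y$ by $w\to y$. If $v$ is adjacent to $m$, replace $m\to y$ and $w\to v$ by $m\to v$ and $w\to y$. Otherwise $v$ equals or is adjacent to $u$, so we can make $w$ unused.
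\end{proof}

\begin{lemma}\label{cycle}
Let $A\subseteq X$ be tight, with $y\in A\cup\bd A$. Suppose that contracting some edges of $G[A\cup\bd A]$, without identifying terminals, leaves a single vertex $g$ of $A$, adjacent to all five terminals, and leaves a cycle of length four or five on $\bd A$. If a terminal $s$ is not on the cycle, suppose that $s$ is pendant and that, if $s=y$, it is adjacent to another terminal. Then $G$ has a sound reduction, which is proper if $|X|\ge2$.
\end{lemma}

\begin{proof}
Make these contractions and contract the strands. Any four terminals include three that are consecutive on the cycle, so Lemma~\ref{test}(iii) shows that we get a reduction $G'$. By Lemma~\ref{test}(ii), the only possible bad piece is $\{\bar s\}$, where $s$ is not on the cycle. Suppose this piece is bad. By Lemma~\ref{strand}(i), $P_s$ is adjacent to another strand. Thus $\bar s$ is a flaw with two inner neighbours, $g$ and a terminal $m$ on the cycle. If $G'$ is stuck, then $\bar sg$ is safe by Lemma~\ref{term}. But every terminal has at least three inner neighbours in $G'/\bar sg$, so that reduction is sound; a contradiction.
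\end{proof}

We shall mostly apply Lemma~\ref{cycle} when $A$ is a single vertex whose link has a cycle of length at least four.

\section{Flaws and blockers}\label{block}

In this section, we show that the blockers in a stuck host are small.

\begin{lemma}\label{big}
Let $G$ be stuck with flaw $y$, let $yt$ be safe, and let $A$ be a blocker of $yt$ with $|A|\ge2$. Then $A$ has a pendant terminal other than $y$ and $t$.
\end{lemma}

\begin{proof}
Assume not. Let $X$ be a maximal tight piece containing $A$, and shrink $A$ to get $G_1$. This reduction is not sound, so at least one of $y$ and $t$ is thin.

Suppose both are thin. By Lemma~\ref{strand}(ii), $(P_y\cup P_t)\cap X\subseteq\{y\}$. If $y\in X$, then $y$ has degree at most three. Thus both strands are single vertices, and $y$ is the flaw of $G_1$. As $yt$ is safe in $G$, some flow of $G$, and hence of $G_1$, leaves $y$ unoccupied. If instead only one of $y$ and $t$ is thin, then it gives the flaw of $G_1$, and the other has at least three inner neighbours.

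In either case, label $\{\bar y,\bar t\}$ as $\{z,m\}$, where $z$ is the flaw of $G_1$. Let $a$ be the neighbour of $z$ in $A$. By Lemma~\ref{term}, $za$ is safe. Put $G_2=G_1/za$ and $B=A-a$. Since $a$ has degree at least five, $z$ has at least four inner neighbours in $G_2$. Lemma~\ref{test}(ii) applies, and the only terminal whose degree can fall is $m$. As $G_2$ is not sound, we deduce the following.

\begin{sublemma}\label{two}
In $G_1$, the inner neighbours of $m$ are $z$, $a$, and one vertex $w$ of $B$. In particular, $y$ and $t$ are not both pendant terminals of $A$.
\end{sublemma}

Now $G_2$ is stuck with flaw $m$. If $|B|=1$, then the other three terminals are adjacent to $z$ in $G_2$, since they are not pendant in $A$. Hence $mw$ is safe by Lemma~\ref{term}. Let $Y$ be a minimal blocker of $mw$.

The piece $Y$ is not contained in $B$, because $w$ is the only neighbour of $m$ in $B$. So $Y$ avoids $B$. It is adjacent to $w$, so it contains $j\ge1$ terminals of $B$. It therefore has at most $4-j$ inner neighbours, and these include $m$ and $w$. As $z$ has at least four inner neighbours, $z\notin Y$. Each terminal of $B$ in $Y$ has a neighbour in $(B-w)\cup z$. Thus $j=1$, and $Y$ has exactly two outer neighbours.

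It follows that $w$ has just one neighbour in $Y$. The neighbours of $m$ in $Y$ are among its two outer neighbours, so $|Y|\ge2$. They are not both in $Y$, since otherwise $Y\cup m$ contradicts Lemma~\ref{outer}. Hence $m$ and $w$ are both pendant terminals of $Y$. By minimality and Lemma~\ref{basic}(ii), no other terminal is pendant. Thus $(G_2,m,w,Y)$ is also a counterexample to the lemma, and it contradicts~\ref{two}.
\end{proof}

For the rest of this section, $G$ is stuck with flaw $y$. A vertex $s$ of $D\cap\bd y$ has at most two neighbours in $\bd y$, since otherwise $\{y,s\}$ is bad. We use this fact freely.

\begin{lemma}\label{small}
Let $yt$ be safe. Then $yt$ has a blocker, and every blocker contains a one-vertex blocker. If some blocker has at least two vertices, then there is a blocker $\{s,x\}$ in which $s$ is a one-vertex blocker and $x$ is adjacent to $s$. If this $x$ is not adjacent to $y$, then $x\in D$ and $x$ is adjacent to every vertex of $\bd s-\{x,y\}$.
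\end{lemma}

\begin{proof}
There is a blocker because $G/yt$ is not sound. Inside a blocker with at least two vertices, choose a minimal such blocker $A$. By Lemmas~\ref{big} and~\ref{basic}(ii), $A-x$ is a blocker for some $x$ in $A$, and $x\in\bd(A-x)$. Thus $A=\{s,x\}$. For the last assertion, $x$ has at least five neighbours among $s$ and the five terminals of $A$.
\end{proof}

\begin{lemma}\label{move}
Suppose $yt$ is safe and its only blocker is the vertex $s$. Then $G/yt$ is stuck with flaw $s$, and the link of $s$ in $G/yt$ contains no $4$-cycle.
\end{lemma}

\begin{proof}
The first part follows from Lemma~\ref{basic}(iii). Such a $4$-cycle would give a cycle of length four or five in the link of $s$ in $G$, contrary to Lemma~\ref{cycle}.
\end{proof}

\begin{lemma}\label{unique}
Suppose the link of $y$ contains a path $abcd$, the edge $yd$ is safe, and $c$ is its only one-vertex blocker. Then $c$ is its only blocker.
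\end{lemma}

\begin{proof}
Otherwise Lemma~\ref{small} gives a blocker $\{c,x\}$ with $x$ adjacent to $c$. Clearly $x\notin\{a,d\}$. If $x=b$, then $\{y,b,c\}$ has only four neighbours. Thus $x$ is not adjacent to $y$, so it is adjacent to $b$ and $d$. The link of $c$ now contains the cycle $ybxd$, contrary to Lemma~\ref{cycle}.
\end{proof}

\section{An outline of the proof of the main theorem}\label{outline}

The lemma in this section shows that the link of the flaw in a stuck host has one of three forms. In Section~\ref{AC}, we eliminate the first and restrict the third. In Section~\ref{B}, we restrict the second. In Section~\ref{soundsec}, we show that a counterexample to Theorem~\ref{local} would have a stuck reduction that violates these restrictions.

In Section~\ref{proof}, we take a limit of counterexamples to Theorem~\ref{main}. The limit is a sound host whose flow comes from a model of $N$. A reduction of this host may permute the paths of the model. We cancel the permutation by repeating the same rerouting at other places.

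\begin{lemma}\label{configs}
Let $G$ be stuck with flaw $y$. Then the link of $y$ is one of the following.
\begin{itemize}
\item[(A)] A path $abcd$, where $b,c\in D$, and $ya$ and $yd$ are safe.
\item[(B)] A $4$-cycle. If $y$ is free, then two adjacent vertices of this cycle are in $D$.
\item[(C)] Two disjoint edges. Each can be labelled $st$ so that $s\in D$ and $yt$ is safe.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose $y$ is free. By Lemma~\ref{small}, every vertex of the link is adjacent, in the link, to a vertex of $D$. If no vertex of $D$ has two neighbours in the link, then all four vertices are in $D$, and (C) holds. Otherwise, some $b\in D$ has neighbours $a$ and $c$ in the link, with $c\in D$. The fourth vertex $d$ is adjacent to a vertex of $\{a,c\}\cap D$. After relabelling, we have a path $abcd$ with $b,c\in D$. The only other possible edge is $ad$, so (A) or (B) holds.

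Now suppose $y$ is bound, with $t_1\to y\to t_2$. Each $t_i$ is adjacent to a vertex of $D$ among the other two neighbours of $y$. If no such vertex is adjacent to both, then (A) or (C) holds. So assume $s\in D\cap\bd y$ is adjacent to both, and let $f$ be the fourth neighbour of $y$. If $f$ is also adjacent to both, then (B) holds.

By symmetry, we may now assume that $f$ is not adjacent to $t_1$. Every blocker of $yt_1$ contains $s$, so it is $\{s\}$ by Lemma~\ref{bound}. Thus $G/yt_1$ is stuck with flaw $s$, and the new vertex has degree at least six. Take $s^-$ and $s^+$ as in Lemma~\ref{bound}. The edge $ss^-$ is safe. Since $s^-$ is adjacent to neither $t_2$ nor $s^+$, this edge has no one-vertex blocker; a contradiction to Lemma~\ref{small}.
\end{proof}

\section{Configurations (A) and (C)}\label{AC}

Throughout this section and the next, $G$ is stuck with flaw $y$. When an edge $yt$ is contracted, we write $t'$ for the new vertex. If $t$ has only one neighbour in the link of $y$, then the degree of $t$ goes up by one, so $t'\notin D$.

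\begin{lemma}\label{slack}
Suppose $G$ has configuration {\rm(C)}, and $st$ is an edge of the link with $t\notin D$. Then $yt$ is an arc of every flow, and $G/yt$ is stuck with flaw $s$ and has configuration {\rm(A)}.
\end{lemma}

\begin{proof}
The edge $ys$ has no one-vertex blocker, so it is not safe. Thus $y$ is bound. In any flow, $y$ is joined by arcs to two non-adjacent vertices, so one of them is $t$. Moreover, $st$ is not an arc, since bypassing $t$ would make $ys$ an arc.

Suppose $yt$ has a blocker $\{s,x\}$. Then $y$ is a pendant terminal of it, and $y$ is unoccupied because $yt$ is an inner arc. By Lemma~\ref{route}(i), $ys$ is safe; a contradiction. Hence $s$ is the only blocker of $yt$.

By Lemma~\ref{move}, $G/yt$ has configuration (A) or (C). It has a flow in which $st'$ is not an arc, and $t'\notin D$. By the first paragraph, applied to $G/yt$, it does not have configuration (C).
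\end{proof}

\begin{lemma}\label{noA}
Configuration {\rm(A)} does not occur.
\end{lemma}

\begin{proof}
Suppose it does. By Lemmas~\ref{unique} and~\ref{move}, $G_1=G/yd$ is stuck with flaw $c$ and has configuration (A) or (C). The link of $c$ contains the edge $d'b$, and $d'\notin D$.

Suppose $G_1$ has configuration (A). Then the link of $c$ is a path $d'bwx$. The same lemmas show that $G_1/cd'$ is stuck with flaw $b$ and has configuration (A) or (C). But its new vertex is not in $D$, and is adjacent to both $a$ and $w$ in the link of $b$. This is impossible in either configuration.

Thus $G/yd$ has configuration (C). By symmetry, so does $G/ya$. Write $\bd b=\{y,a,c,b_1,b_2\}$ in $G$. In $G/ya$, the vertex $a'$ is adjacent to $c$, so it is adjacent to neither $b_1$ nor $b_2$.

By Lemma~\ref{slack}, $G_1/cd'$ is stuck with flaw $b$ and has configuration (A). Its new vertex is not in $D$, so it is an end of the path, and the next vertex is $a$. Hence $a$ is adjacent to $b_1$ or $b_2$; a contradiction.
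\end{proof}

\begin{lemma}\label{C}
Suppose $G$ has configuration {\rm(C)}. Then $\bd y\subseteq D$. The ends $s$ and $t$ of each edge of the link have distinct common neighbours $x$ and $p$ in $D$ such that $x$ is adjacent to all of $\bd s-\{x,y\}$, and $p$ is adjacent to all of $\bd t-\{p,y\}$.
\end{lemma}

\begin{proof}
Lemmas~\ref{slack} and~\ref{noA} give $\bd y\subseteq D$. Assume $yt$ is safe. If $s$ were its only blocker, then $G/yt$ would have configuration (C) with $t'\notin D$, contrary to what we have just shown. So Lemma~\ref{small} gives a blocker $\{s,x\}$ with $x$ as required.

Either $y$ is free, or $yt$ is an arc of a flow, which then leaves $y$ unoccupied with respect to $\{s,x\}$. In both cases, $ys$ is safe. The same argument now gives $p$. If $p=x$, then every neighbour of $\{s,t,x\}$ other than $y$ is adjacent to $x$, so this piece has at most four neighbours; a contradiction.
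\end{proof}

\section{Configuration (B)}\label{B}

The next lemma completes the information that we need about stuck hosts.

\begin{lemma}\label{Blemma}
Suppose $y$ has a neighbour $t$ that is not in $D$. Then $G$ has configuration {\rm(B)}, the flaw $y$ is bound, and $yt$ is an arc of every flow.
\end{lemma}

\begin{proof}
By Lemmas~\ref{noA} and~\ref{C}, $G$ has configuration (B). First we show that

\begin{sublemma}
$y$ is bound.
\end{sublemma}

Suppose $y$ is free. Label the link $abcd$ so that $b,c\in D$ and $a\notin D$. By Lemmas~\ref{unique}, \ref{move}, and~\ref{noA}, $G_1=G/yd$ is stuck with flaw $c$ and has configuration (C). The graph $G_1$ is obtained from $G-y$ by adding the edge $bd$, which lies in the link of $c$.

By Lemma~\ref{C}, $b$ and $d$ have degree five and have common neighbours $x$ and $p$ as described there. They have at most three common neighbours in $G_1$, since $\{b,d\}$ is not bad. Two of these are $a$ and $c$, so $a\in\{x,p\}$. By the symmetry between $b$ and $d$, we may assume that, in $G$,
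\[\bd d=\{y,a,c,p,e\}\quad\text{and}\quad \bd a=\{y,b,d,p,e,s\},\]
where $p$ is adjacent to $b$. The piece $\{y,a,d\}$ has terminals $b,c,p,e,s$, and $s$ is pendant. Contracting $yc$ and $de$ leaves $a$ adjacent to all five terminals, and leaves the cycle $cbpe$. This contradicts Lemma~\ref{cycle}, so $y$ is bound.

Now take a flow, with $t_1\to y\to t_2$, and suppose $t\notin\{t_1,t_2\}$. The fourth neighbour $s$ of $y$ is then the only one-vertex blocker of $yt_1$. By Lemmas~\ref{small} and~\ref{bound}, it is the only blocker. Thus $G/yt_1$ is stuck with flaw $s$ and has configuration (C). One edge of the link is $t_1't_2$, so the other is $s^-s^+$. This contradicts Lemma~\ref{bound}.
\end{proof}

\section{Sound hosts}\label{soundsec}

In this section, we prove the local version of the main theorem.

\begin{lemma}\label{nostick}
In a stuck host, the flaw is not a terminal of a maximal tight piece $X$ whose inner neighbours are one vertex $w$ of $X$ and one terminal $m$.
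\end{lemma}

\begin{proof}
Suppose it is. As $w$ has no outer neighbour, we have configuration (C), and $wm$ is an edge of the link. By Lemma~\ref{C}, $m\in D$, and $w$ and $m$ have two common neighbours besides the flaw. Thus $m$ has four inner neighbours. It also has two outer neighbours; a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
Suppose $G$ is sound, $H\ne\emptyset$, and $G$ has no proper sound reduction. Then every reduction of $G$ that has a flaw is stuck.
\setcounter{sublemma}{0}

\begin{sublemma}\label{pairs}
No tight piece has exactly two vertices.
\end{sublemma}

Suppose $A=\{u,v\}$ is tight. Each of $u$ and $v$ is adjacent to at least four terminals. Let $X$ be a maximal tight piece containing $A$, and fix a flow. When $|S^-|=2$, call the terminal of $X$ outside $S^-\cup S^+$ \emph{spare}. Otherwise, no terminal is spare.

First let $X\ne A$, and shrink $A$. By Lemmas~\ref{strand}(iii) and~\ref{nostick}, there are two bad terminals, $\bar a$ and $\bar b$. We may assume that $a$ is adjacent to $u$, that $b$ is adjacent to $v$, and that $\bar a$ is not spare. Contract $u\bar a$ as well. Then $\bar a$ is adjacent to $v$ and to at least three other terminals, so Lemma~\ref{test} applies and gives a reduction.

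The only terminal whose degree can fall in this last contraction is $\bar m$, where $P_m$ is the strand adjacent to $P_a$. Some third strand is adjacent to $P_m$. Otherwise, by Lemma~\ref{strand}(ii), shrinking would not have changed the degree of $a$. Thus $\bar m$ keeps three inner neighbours, and $\bar b$ is the flaw. This contradicts Lemma~\ref{nostick}.

Hence $X=A$. An \emph{option} for a terminal $t$ is an edge from $t$ to one vertex of $A$ such that the other vertex of $A$ is adjacent to the other four terminals. Every pendant terminal has an option. If at most one terminal is pendant, then every terminal has an option. Let $c(t)$ be the number of terminals in $D$ that are adjacent to $u$, $v$, and $t$. By Lemma~\ref{outer}, each terminal is counted for at most one $t$.

Contracting an option makes $t$ adjacent to at least three other terminals. By Lemma~\ref{test}, the bad pieces are then the terminals counted by $c(t)$. The contraction is a reduction unless $t$ is spare and no edge joins $S^-$ to $S^+$. By Lemma~\ref{nostick}, no option with $c(t)\le1$ gives a reduction.

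If at most one terminal is pendant, then at least three terminals have $c(t)\le1$, and one of these is not spare; a contradiction. So there are two pendant terminals, $a$ and $b$, and $c(a)+c(b)\le3$. Assume $c(a)\le1$. Then $a$ is spare and no edge joins $S^-$ to $S^+$. It follows that $c(b)\le1$. As $b$ is not spare, this is a contradiction. Thus \ref{pairs} holds.

Call a tight piece \emph{large} if it has more than one vertex.

\begin{sublemma}\label{large}
Large tight pieces are maximal, have no pendant terminals, and are pairwise disjoint and non-adjacent.
\end{sublemma}

Let $X$ be a minimal large tight piece. By \ref{pairs} and Lemma~\ref{basic}(ii), it has no pendant terminal. By Lemma~\ref{strand}(iii), shrinking it gives a sound reduction, so $X$ is maximal. Hence every large tight piece is both minimal and maximal, and distinct ones are disjoint.

Suppose another large tight piece $Y$ has a neighbour in $X$. That neighbour is not a pendant terminal of $Y$, so $Y$ contains $j\ge2$ terminals of $X$. By Lemma~\ref{outer}, $Y$ has at most $4-j$ inner neighbours. Thus $Y$ contains just two terminals, $s$ and $s'$. Both are adjacent to two vertices $x_2$ and $x_3$ of $X$, and neither is adjacent to the set $T$ of the other three terminals.

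Now $X-\{x_2,x_3\}$ is tight, so it is a single vertex $x_1$, adjacent to $x_2$, $x_3$, and all of $T$. Each vertex of $T$ is adjacent to $x_2$ or $x_3$. Each of $x_2$ and $x_3$ has a neighbour in $T$, since it has degree at least five. Fix a flow, and choose the labels so that $s'$ is not spare and $x_3$ has two neighbours in $T$.

Contract $x_2s$ and $x_3s'$. The terminals now induce a connected graph. Both $s$ and $s'$ have at least three inner neighbours, and the vertices of $T$ keep their degrees. So there is no bad piece. If a terminal is spare, then three of the other four induce a connected graph, so an edge joins $S^-$ to $S^+$. By Lemma~\ref{test}, we have a proper sound reduction. This contradiction proves~\ref{large}.

Let $X$ be a large tight piece if one exists, and let $X=H$ otherwise. Call an edge \emph{plain} if all its blockers are single vertices. By~\ref{large}, every edge with an end in $X$ is plain.

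\begin{sublemma}\label{exists}
$X$ meets $D$.
\end{sublemma}

If $X=H$, then there is a safe edge, and it has a blocker. Suppose $X$ is a large tight piece that avoids $D$. A terminal in $D$ has at least two neighbours in $X$ and two outer neighbours, so it is adjacent to at most one terminal. If every terminal were adjacent to a terminal in $D$, then the five terminals would induce a perfect matching. So some terminal is not, and an edge from it to $X$ has no blocker. As $|X|\ge3$, contracting that edge gives a sound reduction by Lemmas~\ref{basic}(iii) and~\ref{test}(iii); a contradiction.

\begin{sublemma}\label{arc}
If a plain edge is an arc of a flow and has at most one blocker, then it has exactly one, and that flow has an arc between the blocker and an end of the edge.
\end{sublemma}

To see this, contract the edge. The result is not sound, so there is one blocker, and it becomes the flaw. By~\ref{pairs}, the new vertex is not in $D$. Thus \ref{arc} follows from Lemma~\ref{Blemma}.

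Now let $v$ be any vertex of $X\cap D$.

\begin{sublemma}\label{twob}
Every edge that is safe at $v$ has at least two blockers.
\end{sublemma}

Suppose $vt$ is safe at $v$ and has just one blocker, $s$. Then $G/vt$ is stuck with flaw $s$, and its new vertex is not in $D$. By Lemma~\ref{Blemma}, it has configuration (B), so the link of $s$ in $G$ has a cycle of length at least four.

Assume first that $X$ is a large tight piece. If $s\in X$, we contradict Lemma~\ref{cycle}. So $s$ is a terminal. It has at least two neighbours in $X$ and at least two outer neighbours, and no edge joins these two sets. Its link therefore has no cycle of length at least four; a contradiction.

Thus $X=H$, and every edge is plain. Take a flow of $G$ that avoids $v$ or has $vt$ as an arc. By Lemma~\ref{Blemma} and symmetry, the flow it induces in $G/vt$ contains $t_1\to s\to t_2$, where $t_2$ is the new vertex. In $G/vt$, the vertex $s$ is bound and $st_1$ has a one-vertex blocker $p$. This vertex is adjacent to $t_1$ and $t_2$. By Lemma~\ref{bound}, $p^-\to p\to p^+$, where $p^-$ is adjacent to neither $t_2$ nor $p^+$. Nor is $p^-$ adjacent to $s$, since $p$ already has two neighbours in the link of $s$. Hence, in $G$, only $t_1$ can be a blocker of $p^-p$. No arc joins $t_1$ to $p^-$ or $p$. This contradicts~\ref{arc}, so \ref{twob} holds.

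By \ref{pairs}, a vertex of $D\cap\bd v$ has at most two neighbours in $\bd v$.

\begin{sublemma}\label{vfree}
$v$ is free.
\end{sublemma}

Suppose $v$ is bound, with $t_1\to v\to t_2$. By~\ref{twob}, each $t_i$ is adjacent to two vertices of $D$ among the other three neighbours of $v$. So one such vertex $p$ is adjacent to both. By Lemma~\ref{bound}, $p^-\to p\to p^+$, and $p^-$ is adjacent to neither $t_2$ nor $p^+$. It is not adjacent to $v$ either.

The edge $p^-p$ is plain. This is clear if $p\in X$. Otherwise, $p$ is a terminal of the large tight piece $X$, and $p^-$ and $p^+$ are its outer neighbours. Thus $X$ is not a blocker of $p^-p$. By~\ref{large}, any other large blocker avoids $X\cup\bd X$ and contains two neighbours of $p$ other than $p^-$, which is impossible. Only $t_1$ can be a blocker of $p^-p$, so we contradict~\ref{arc}. Hence \ref{vfree} holds.

By \ref{twob} and~\ref{vfree}, each of the five vertices in the link of $v$ has at least two neighbours there that are in $D$. Each vertex of $D$ has at most two neighbours in the link. So the link is a $5$-cycle contained in $D$.

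If $X$ is a large tight piece, this contradicts Lemma~\ref{cycle}. Hence there is no large tight piece, and the conclusion applies to every vertex of $D$. Ten edges leave the piece $\{v\}\cup\bd v$. Since the link of each neighbour of $v$ is a $5$-cycle, every neighbour of this piece meets at least two of these edges. The piece is therefore bad or tight. This contradiction completes the proof.
\end{proof}

\section{The proof of the main theorem}\label{proof}

In this section, we pass from hosts to finite graphs. Besides Ramsey's Theorem and \L o\'s's Theorem on ultraproducts, we use two results. The first is due to Mader~\cite{mader}. The second is the rooted form of the Graph Minor Theorem of Robertson and Seymour~\cite{rs20,rs23}.

\begin{theorem}\label{mader}
Let $C$ be a cycle in a $k$-connected graph. If deleting any one edge of $C$ destroys $k$-connectivity, then $C$ has a vertex of degree $k$.
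\end{theorem}

\begin{theorem}\label{wqo}
Let $J_1,J_2,\ldots$ be finite graphs, each with distinct roots labelled $1,\ldots,j$. Then, for some $i<i'$, the graph $J_i$ is a minor of $J_{i'}$ in such a way that the branch set of each root contains the root with the same label.
\end{theorem}

Let $M$ be a subdivision of a simple graph $N'$. We call the vertices of $N'$ the \emph{nodes} of $M$, and we call the paths that replace its edges the \emph{threads}.

\begin{lemma}\label{pump}
There is a non-decreasing function $q$, with $q(k)\ge k$, having the following property. Let $G$ be a finite $5$-connected graph containing a subdivision of a simple graph $N'$. Let $X$ be a set of vertices that contains no node, with $d(X)\le k$ and $|X|>q(k)$. Then $G$ has a $5$-connected proper minor that contains a subdivision of $N'$, and the number of edges lost is at most the number that meet $X$.
\end{lemma}

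\begin{proof}
Put $S=\bd X$, number its vertices, and let $J$ be the graph on $X\cup S$ formed by the edges that meet $X$. The \emph{type} of $J$ records $|S|$ and the following two sets of data.
\begin{itemize}
\item[(a)] For each partition $(U_1,C,U_2)$ of $V(J)$ with $|C|\le4$ and no edge between $U_1$ and $U_2$, it records $U_1\cap S$, $U_2\cap S$, $|C|$, and which $U_i$ are empty.
\item[(b)] It records the simple graphs on $S$ whose edges can be realized by internally disjoint paths with interiors in $X$.
\end{itemize}
For fixed $k$, there are finitely many types. Suppose the lemma fails for $k$. By Theorem~\ref{wqo}, there are counterexamples $(G,X)$ and $(G',X')$ with $6\le|X'|<|X|$ such that $J'$ is a rooted minor of $J$ of the same type. Replacing $J$ by $J'$ in $G$ gives a proper minor of $G$. By (a), a vertex cut of size at most four in this minor would give one in $G$. By (b), this minor contains a subdivision of $N'$; a contradiction.
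\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
\setcounter{sublemma}{0}
Assume the theorem fails. For each integer $n\ge28$, put
\[Q=q(6n),\qquad \Delta=Q+n,\qquad \rho=2Q,\qquad L=64n\Delta^{\rho+1}.\]
Choose $h\ge 7L+30n$ sufficiently large in terms of $n$, and take a counterexample $(G,N)$ for $h$. For now, we suppress the dependence on $n$. Put $V=V(G)$, $\nu=|V(N)|$, and $c=8\nu^2$. Since $c+1\le(\nu+1)^4$, we may assume that $|V|\ge K(c+1)^K$ for any given $K$ that depends only on $n$. In particular, $|V|\ge cL$.

A minimal model of $N$ in $G$ is a subdivision $M$ of a simple graph $N'$ with an $N$-minor, where $M$ has at most $2\nu^2$ nodes and $3\nu^2$ threads. Let $W$ consist of the nodes and their neighbours in $M$. Then $|W|\le c$.

No edge outside $M$ can be deleted keeping $5$-connectivity. By Theorem~\ref{mader}, every subgraph of $G-E(M)$ has a vertex of degree at most five. Thus $|E(G)|\le7|V|$, and a set $X$ that contains no node meets at most $7|X|+5d(X)$ edges. Lemma~\ref{pump} now gives the following.

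\begin{sublemma}\label{gap}
If $X$ contains no node, $d(X)\le j\le6n$, and $|X|\le L$, then $|X|\le q(j)$.
\end{sublemma}

Choose a family $\mathcal A$ of $\ell$ disjoint subsets of $V-W$, each with more than $Q$ vertices, such that $\sum_{A\in\mathcal A}d(A)\le c+2n\ell$ and at most $c+n\ell$ vertices lie in no member. Subject to this, let $\ell$ be as large as possible. The family $\{V-W\}$ shows that $\ell\ge1$.

\begin{sublemma}\label{unbreak}
Let $(Y_1,C,Y_2)$ be a partition of $V$ with $|C|\le n$ and no edge between $Y_1$ and $Y_2$. For each $A\in\mathcal A$, one of $A\cap Y_1$ and $A\cap Y_2$ has at most $Q$ vertices.
\end{sublemma}

Otherwise, we could replace $A$ by these two sets, because $d(A\cap Y_1)+d(A\cap Y_2)\le d(A)+2n$.

If $\ell\ge c$, then at least half of the members of $\mathcal A$ have at most $6n$ neighbours. By~\ref{gap}, each of these has more than $L$ vertices. Thus $\ell\le2|V|/L$, and this also holds when $\ell<c$. Hence $\sum_{A\in\mathcal A}d(A)\le5n|V|/L$, and at most $3n|V|/L$ vertices lie in no member.

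For $A\in\mathcal A$, call a vertex \emph{$A$-light} if it has at most $\Delta$ neighbours in $A$. A vertex $v$ of $A$ is \emph{deep} if every path of $A$-light vertices that starts at $v$ and has length at most $\rho$ stays in $A$.

For $r\ge2$, let $B_r(v)$ be the set of vertices joined to $v$ by a path of length at most $r$ whose vertices all have degree at most $r$. Then $|B_r(v)|\le r^{r+1}$. Call $v$ \emph{tame} if, for all $r\ge2$, no edge of $M$ joins $B_r(v)$ to a vertex that is not a node and has degree more than $2^{r+8}r^{r+1}$.

\begin{sublemma}\label{many}
At least $|V|/4$ vertices are deep, tame, and of degree at most $28$.
\end{sublemma}

At most $d(A)\Delta^{\rho+1}$ vertices of $A$ are not deep. By the choice of $L$, at most $|V|/8$ vertices of $G$ are not deep. At most $14|V|/\delta$ vertices have degree more than $\delta$, and each that is not a node has at most two neighbours in $M$. So the number of vertices that are not tame is at most $\sum_{r\ge2}28|V|/2^{r+8}<|V|/8$. At least half of the vertices have degree at most $28$, and \ref{many} follows.

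For a vertex $v$ as in~\ref{many}, the ball $B_n(v)$ lies in a member of $\mathcal A$, and so avoids $W$. Greedily, we can choose at least $|V|/(4n^{2n+2})$ such balls that are pairwise disjoint. Number the vertices of each ball, starting with its centre, and fix a direction on each thread. Each vertex lies on at most one of at most $c$ threads. By the pigeonhole principle, Ramsey's Theorem, and the choice of $h$, there are $n$ of these balls, $B^1,\ldots,B^n$, with the following properties. Here $x^i$ is the vertex of $B^i$ with number $x$.
\begin{itemize}
\item[(a)] The numberings give isomorphisms between the graphs $G[B^i]$ that preserve the edges of $M$.
\item[(b)] For each $x$, either $x^1,\ldots,x^n$ all lie on the same thread, or none is in $M$.
\item[(c)] When $x^i$ and $z^j$ lie on the same thread, their order depends only on $x$, on $z$, and on whether $i<j$, $i=j$, or $i>j$.
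\end{itemize}

By (c), each sequence $x^1,\ldots,x^n$ in $M$ is monotone along its thread. Two such sequences on the same thread are related in one of two ways. Either one entirely precedes the other, or they are \emph{interleaved}, meaning that, in one of the two directions, $x^i$ and $z^i$ both precede $x^j$ and $z^j$ whenever $i<j$. Being interleaved is an equivalence relation.

For each class $\kappa$, let $T_\kappa$ be the shortest subpath of its thread that contains all of its vertices, directed so that the superscripts increase. The paths $T_\kappa$ are pairwise disjoint. Let $T_\kappa^i$ be the subpath of $T_\kappa$ from its first to its last vertex in $B^i$. Then $T_\kappa^1,\ldots,T_\kappa^n$ are disjoint and occur in that order.

We now restore the subscript $n$, and let $v_n$ be the centre of $B^1$. Take the ultraproduct of the graphs $G_n$ over a non-principal ultrafilter; ``almost all'' refers to this ultrafilter. In the subgraph induced by the vertices of finite degree, let $H$ be the vertex set of the component that contains $(v_n)$. Let $Z=\bd H$, and let $G_\infty$ be the subgraph induced by $H\cup Z$.

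For each vertex $(x_n)$ of $H$, there is a fixed $r$ such that $x_n\in B_r(v_n)\subseteq B^1$ for almost all $n$. No neighbour of $x_n$ in $M_n$ is a node. As $v_n$ is tame, those neighbours have bounded degree, and so give vertices of $H$. Thus the edges of the $M_n$ at $H$, directed along the paths $T_\kappa$, form a set $R$ of arcs satisfying (H3). By~\ref{gap}, (H2) holds. Since the $G_n$ are $5$-connected and have order tending to infinity, $G_\infty$ is a sound host.

By Theorem~\ref{local}, $G_\infty$ has a proper sound reduction $G_\infty/F$, where we may assume that $F$ is a forest. Lift a flow of this reduction to $G_\infty$ by choosing a path through each blob that it uses. We get a flow $R'$ that avoids every blob meeting $Z$, and meets each other blob in a path or not at all. Let $U$ be the finite set of vertices of $H$ that meet an edge of $F$ or an arc on which $R$ and $R'$ differ. For almost all $n$, we have corresponding sets $F_n$ and $U_n$ in $G_n$, with $U_n\subseteq B^1$.

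\begin{sublemma}\label{keepN}
For almost all $n$, the graph $G_n/F_n$ has an $N_n$-minor.
\end{sublemma}

By (a), the change from $R$ to $R'$ can be copied in any $B^i$. After cycles are discarded, it replaces the paths $T_\kappa^i$ by disjoint paths from their first vertices to their last vertices. These paths use no other vertex of $M_n$. The new path that starts where $T_\kappa^i$ starts ends where $T_{\pi(\kappa)}^i$ ends, for some permutation $\pi$ of the classes. By (a) and (c), $\pi$ does not depend on $i$. It moves at most $|U|$ classes.

Let $m=|U|!$, and assume $n\ge m$. Make the change in each of $B^1,\ldots,B^m$. Since $\pi^m$ is the identity, the path that enters at the start of $T_\kappa^1$ leaves at the end of $T_\kappa^m$. We therefore get another subdivision of $N_n'$ in $G_n$. Each blob of $F_n$ meets this subdivision in at most one vertex or in a subpath of the interior of a thread. Thus \ref{keepN} holds.

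\begin{sublemma}\label{keep5}
For almost all $n$, the graph $G_n/F_n$ is $5$-connected.
\end{sublemma}

Suppose not. For almost all $n$, there is a partition $(Y_1,C,Y_2)$ of $V(G_n)$ into unions of blobs, where $C$ consists of at most four blobs, and $Y_1$ and $Y_2$ are non-empty and non-adjacent. Note that $|C|\le4+|F|\le n$. Let $A$ be the member of $\mathcal A$ that contains $v_n$. By~\ref{unbreak}, we may assume that $|A\cap Y_1|\le Q$. Then every vertex of $Y_1$ is $A$-light.

Let $Y$ be the vertex set of a component of $G_n[Y_1]$. It is a union of blobs. It has at least five neighbours, so two of them lie in the same blob, and one of these two is in $U_n$. Thus a path of $A$-light vertices, of length bounded independently of $n$, joins $v_n$ to $Y$. Since $v_n$ is deep, $|A\cap Y|\le Q$, and $\rho=2Q$, it follows that $Y\subseteq A$ for almost all $n$.

By~\ref{gap}, $|Y|\le q(4+|F|)$. Hence the sets $Y$ have bounded size, and their vertices have bounded degree. They therefore define a piece of $G_\infty$. Its image in $G_\infty/F$ has at most four neighbours. This contradiction proves~\ref{keep5}.

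Finally, each blob has at most one vertex outside $U_n$. So the number of edges lost in forming $G_n/F_n$ is at most the sum of the degrees of the vertices in $U$. This number does not depend on $n$, so it is at most $h_n$ for almost all $n$. By \ref{keepN} and~\ref{keep5}, $(G_n,N_n)$ is then not a counterexample. This contradiction completes the proof of the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{meta} Bodlaender, H. L., Fomin, F. V., Lokshtanov, D., Penninkx, E., Saurabh, S., and Thilikos, D. M., (Meta) kernelization, \emph{J. ACM} \textbf{63} (2016), Article 44.

\bibitem{chitnis} Chitnis, R., Cygan, M., Hajiaghayi, M., Pilipczuk, M., and Pilipczuk, M., Designing FPT algorithms for cut problems using randomized contractions, \emph{SIAM J. Comput.} \textbf{45} (2016), 1171--1229.

\bibitem{cmochain} Chun, C., Mayhew, D., and Oxley, J., A chain theorem for internally $4$-connected binary matroids, \emph{J. Combin. Theory Ser. B} \textbf{101} (2011), 141--189.

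\bibitem{cmo9} Chun, C., Mayhew, D., and Oxley, J., Towards a splitter theorem for internally $4$-connected binary matroids IX: The theorem, \emph{J. Combin. Theory Ser. B} \textbf{121} (2016), 2--67.

\bibitem{co7} Chun, C. and Oxley, J., Towards a splitter theorem for internally $4$-connected binary matroids VII, arXiv:1608.01027.

\bibitem{gz} Geelen, J. and Zhou, X., A splitter theorem for internally $4$-connected binary matroids, \emph{SIAM J. Discrete Math.} \textbf{20} (2006), 578--587.

\bibitem{jt} Johnson, T. and Thomas, R., Generating internally four-connected graphs, \emph{J. Combin. Theory Ser. B} \textbf{85} (2002), 21--58.

\bibitem{kntw} Kawarabayashi, K., Norine, S., Thomas, R., and Wollan, P., $K_6$ minors in $6$-connected graphs of bounded tree-width, \emph{J. Combin. Theory Ser. B} \textbf{136} (2019), 1--32.

\bibitem{kt} Kawarabayashi, K. and Thorup, M., The minimum $k$-way cut of bounded size is fixed-parameter tractable, \emph{Proc. 52nd IEEE Symposium on Foundations of Computer Science} (2011), 160--169.

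\bibitem{kr02} Kriesell, M., A survey on contractible edges in graphs of a prescribed vertex connectivity, \emph{Graphs Combin.} \textbf{18} (2002), 1--30.

\bibitem{kr07} Kriesell, M., How to contract an essentially $6$-connected graph to a $5$-connected graph, \emph{Discrete Math.} \textbf{307} (2007), 494--510.

\bibitem{kr11} Kriesell, M., Minimal connectivity, arXiv:1101.2357.

\bibitem{mader} Mader, W., Ecken vom Grad $n$ in minimalen $n$-fach zusammenh\"angenden Graphen, \emph{Arch. Math. (Basel)} \textbf{23} (1972), 219--224.

\bibitem{martinov} Martinov, N., Uncontractable $4$-connected graphs, \emph{J. Graph Theory} \textbf{6} (1982), 343--344.

\bibitem{negami} Negami, S., A characterization of $3$-connected graphs containing a given graph, \emph{J. Combin. Theory Ser. B} \textbf{32} (1982), 69--74.

\bibitem{qgy} Qin, C., Guo, X., and Yang, W., The contractible subgraph of $5$-connected graphs, \emph{Czechoslovak Math. J.} \textbf{63} (2013), 671--677.

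\bibitem{rs20} Robertson, N. and Seymour, P. D., Graph minors XX. Wagner's conjecture, \emph{J. Combin. Theory Ser. B} \textbf{92} (2004), 325--357.

\bibitem{rs23} Robertson, N. and Seymour, P. D., Graph minors XXIII. Nash-Williams' immersion conjecture, \emph{J. Combin. Theory Ser. B} \textbf{100} (2010), 181--205.

\bibitem{seymour} Seymour, P. D., Decomposition of regular matroids, \emph{J. Combin. Theory Ser. B} \textbf{28} (1980), 305--359.

\bibitem{tutte} Tutte, W. T., A theory of $3$-connected graphs, \emph{Indag. Math.} \textbf{23} (1961), 441--455.

\end{thebibliography}
\end{document}
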